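\documentclass[oneside]{amsart}
\usepackage{amssymb, amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\ii}{{\rm i}}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[LEVI-FLAT HYPERSURFACES IN TORI AND K3 SURFACES]
{ON THE EXISTENCE OF LEVI-FLAT HYPERSURFACES WITH POSITIVE NORMAL
BUNDLE IN TORI AND K3 SURFACES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every complex torus of dimension two, and every K3
surface of Picard number less than 20, contains a Levi-flat
hypersurface with positive normal bundle and dense leaves, of class
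$C^{1,\alpha}$ for all $\alpha<1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact K\"ahler manifold and let $M\subset X$ be a
closed real hypersurface of class at least $C^1$. One says that $M$ is
{\it Levi-flat} if it carries a foliation $\FF$ by complex
hypersurfaces. The {\it normal bundle} $N_\FF=TX|_M/T\FF$ is then
holomorphic along the leaves. We call it {\it positive} if it has a
hermitian metric, continuous on $M$ together with its leafwise
derivatives, whose curvature along the leaves is positive. Positivity
expresses a contraction of the holonomy, and it would be automatic in
${\mathbb C}P^n$. Which manifolds contain a Levi-flat hypersurface
with positive normal bundle?

For $\dim X\ge 3$ there is a series of nonexistence theorems, under
various regularity assumptions. They are due to Lins Neto \cite{Lin}
and Siu \cite{Siu} for projective spaces, and to Brunella \cite{Br1}
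and Biard--Iordan \cite{BI} for K\"ahler manifolds. The related
conjecture of \cite{Br1} on foliations with ample normal bundle was
proved by Adachi and Brinkschulte \cite{AB}.

For surfaces there are examples. The basic one is the invariant circle
bundle in the flat ${\mathbb C}P^1$-bundle defined by the
uniformisation of a curve of genus at least two \cite{DO}. It is {\it
Anosov}: its Levi foliation is the weak stable foliation of an Anosov
flow, here the geodesic flow. As far as we know, all the published
K\"ahler examples come from flat ${\mathbb C}P^1$-bundles by quotients,
modifications and ramified coverings. They are therefore invariant by
holomorphic foliations, and they live on rather special surfaces.
Deroin and Dupont \cite{DD} proved that a surface of general type
contains no Anosov Levi-flat hypersurface, even of class $C^1$.

Between ruled surfaces and surfaces of general type lie the tori and
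the K3 surfaces. Several Levi-flat hypersurfaces are known there: the
linear ones, the unions of fibres of an elliptic fibration, those of
Nemirovski and Ohsawa \cite{Nem} \cite{Oh1} \cite{Oh2}, and those of
Koike--Uehara \cite{KU} and Lequen \cite{Leq}. All of them have a
transverse invariant measure, which is incompatible with positivity.
Moreover, a very general torus has only linear holomorphic foliations,
and a very general K3 surface has none. One might thus expect another
nonexistence theorem. We shall prove the opposite.

\begin{theorem}\label{main}
Let $X$ be a complex torus of dimension two, or a K3 surface of Picard
number less than $20$. Then $X$ contains a compact connected Levi-flat
hypersurface $M$ such that:
\begin{enumerate}
\item[(i)] $M$ is of class $C^{1,\alpha}$ for every $\alpha<1$; more
precisely, its tangent hyperplane has modulus of continuity
$O(r\log\frac1r)$;
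\item[(ii)] the Levi foliation is topologically conjugate to the weak
stable foliation of the geodesic flow of a closed hyperbolic surface;
\item[(iii)] the normal bundle is positive;
\item[(iv)] $X\setminus M$ has two components, both strongly
pseudoconvex, and both Stein if $X$ contains no smooth rational curve.
\end{enumerate}
\end{theorem}

By (ii), every leaf is dense in $M$ and there is no transverse
invariant measure. The hypothesis on the Picard number excludes only
countably many K3 surfaces.

Brunella suggested in \cite{Br1} that positivity could force the Levi
foliation of a $C^\infty$ hypersurface to extend holomorphically. No
such principle holds in class $C^{1,\alpha}$:

\begin{corollary}\label{cor}
If $X$ has Picard number zero, then the hypersurface $M$ of Theorem
\ref{main} is not invariant by any holomorphic foliation defined on a
neighbourhood of it. In particular, $M$ is not real analytic.
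\end{corollary}

These hypersurfaces are born from curves. When a holomorphic
symplectic surface is deformed so that a curve of genus at least two
disappears, the curve is replaced by a thin Levi-flat tube.

\begin{theorem}\label{tube}
Let $(X_t,\Omega_t)$, $t\in(-1,1)$, be a smooth family of holomorphic
symplectic surfaces, not necessarily compact, on a fixed smooth
manifold. Let $\Sigma\subset X_0$ be a smooth compact connected
complex curve of genus at least two, and suppose that
$$\frac{d}{dt}\Big|_{t=0}\int_\Sigma\Omega_t\ne 0 .$$
Then, for every small $t\ne0$, $X_t$ contains a compact connected
Levi-flat hypersurface $M_t$ satisfying (i), (ii) and (iii). It bounds
a disc bundle over $\Sigma$, and it shrinks to $\Sigma$ as $t\to0$.
\end{theorem}

The proof goes as follows. After rescaling, a neighbourhood of
$\Sigma$ in $X_t$ converges to a twisted cotangent bundle of $\Sigma$.
This is an open part of the flat bundle mentioned above, and it
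contains the Anosov hypersurface. We prove that this hypersurface
survives every small perturbation of the holomorphic symplectic form.
Each leaf can be perturbed in infinitely many ways, and the difficulty
is to choose perturbations which do not cross. In Section 2 we choose
those which admit a bounded generating function. In Section 3 we show
that the gap between two such leaves is described by a quasiconformal
homeomorphism, which gives both disjointness and regularity. Section 4
deals with the complement. In Section 5 we pass from an open set of
surfaces to all those of Theorem \ref{main}. For tori we use
isogenies. For K3 surfaces we use Verbitsky's description of the
orbits of periods \cite{Ver}, as Lequen \cite{Leq} did for linear
hypersurfaces. The last Section indicates the limits of the method; in
particular, it does not decide the case of ${\mathbb C}P^2$.

\section{Construction of the leaves}

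A {\it holomorphic symplectic form} on a real 4-manifold is a closed
complex 2-form $\sigma$ such that $\sigma\wedge\sigma=0$ and
$\sigma\wedge\bar\sigma$ vanishes nowhere. It is a holomorphic 2-form
for a unique complex structure. A real surface is a complex curve if
and only if $\sigma$ vanishes on it.

Let $\Sigma=\Gamma\backslash\HH$ be a closed oriented hyperbolic
surface, where $\HH=\{z=x+\ii y\ |\ y>0\}$. Let $A$ be the area form
and $*$ the Hodge operator on 1-forms, so that $*dx=dy$ and
$d*du=(\Delta u)A$. We identify the real cotangent bundle $T^*\Sigma$
with the canonical bundle by $p\mapsto -*p+\ii p$. Let $\lambda$ be
its holomorphic Liouville form, and let $m_\kappa$ be the fibrewise
multiplication by $\kappa\in{\mathbb C}$. Forms on $\Sigma$ are
tacitly pulled back to $T^*\Sigma$. Our model is the holomorphic
symplectic form
$$\sigma_0=d\lambda-\ii A .$$
If $q$ is a real 1-form, seen as a section of the cotangent bundle,
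then
\begin{equation}\label{pull}
q^*\sigma_0=-d*q+\ii(dq-A).
\end{equation}
Set $W=\{|p|\le2\}$ and $W'=\{|p|\le\frac32\}$ in $T^*\Sigma$. This
Section and the next one are devoted to the following stability
result.

\begin{proposition}\label{stab}
There is an open neighbourhood ${\mathcal U}_\Sigma$ of $\sigma_0$, in
the $C^\infty$ topology on $W$, with the following property. For every
holomorphic symplectic form $\sigma\in{\mathcal U}_\Sigma$, the
interior of $(W,\sigma)$ contains a compact connected Levi-flat
hypersurface which satisfies (i), (ii), (iii) and bounds a disc bundle
over $\Sigma$.
\end{proposition}

In the proof, the constants implied by $\lesssim$ and $O(\cdot)$ are
uniform on $\HH$, independent of the leaves under consideration, and
independent of $\sigma$ near $\sigma_0$. The letter $\varepsilon$
denotes various positive numbers which depend only on $\sigma$ and
tend to $0$ as $\sigma\to\sigma_0$.

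We first normalise the imaginary part of $\sigma$, keeping one real
parameter free.

\begin{lemma}\label{moser}
There are embeddings $\psi_s:W'\to W$ and constants $\kappa_s\ne0$,
$s\in[-1,1]$, such that
$$\kappa_s\psi_s^*\sigma=\sigma_0+sA+E_s ,$$
where $E_s$ is a real 2-form which tends to $0$ in
$C^\infty([-1,1]\times W')$ as $\sigma\to\sigma_0$.
\end{lemma}

\begin{proof}
Multiply $\sigma$ by a constant close to $1$, so that $\sigma$ and
$\sigma_0$ have the same integral on the zero section. Then
$\sigma-\sigma_0$ has a $C^\infty$-small primitive, given by the
homotopy formula along the fibres and the Green operator of $\Sigma$.
The operation $(1+\ii s)\,m_{1/(1+\ii s)}^*$ transforms $\sigma_0$
into $\sigma_0+sA$. It therefore transforms $\sigma$ into
$\sigma_0+sA+d\beta_s$, with $\beta_s$ small and smooth in $s$. Now
apply Moser's method to the path of real symplectic forms
$\im\sigma_0+t\,d\im\beta_s$, $0\le t\le1$. The vector fields involved
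are small and smooth in $s$, so their flows are defined on $W'$ up to
time one and are close to the identity.
\end{proof}

Let us describe the leaves of the model. For distinct
$\xi,\eta\in\partial\HH$ define a 1-form $p_\xi$ and a function
$a_{\xi\eta}:\HH\to(0,\pi)$ by
$$p_\infty=\frac{dx}{y},\qquad a_{\infty\eta}(z)=\arg(z-\eta),$$
and by equivariance under $PSL(2,{\mathbb R})$. Then $|p_\xi|=1$,
$dp_\xi=A$ and $d*p_\xi=0$. By (\ref{pull}), the graphs of the $p_\xi$
are complex curves. They foliate the unit cotangent bundle
$$M_0\simeq\Gamma\backslash(\HH\times\partial\HH),$$
and this foliation, whose leaves are the images of the
$\HH\times\{\xi\}$, is the weak stable foliation of the geodesic flow.

The function $a_{\xi\eta}$ is harmonic, with boundary values $\pi$ on
the positive arc from $\xi$ to $\eta$ and $0$ on the other arc. Put
$\delta_{\xi\eta}=\sin a_{\xi\eta}$. Taking $\xi=\infty$, one checks
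that
\begin{equation}\label{model}
p_\eta-p_\xi=2\,da_{\xi\eta},\qquad |da_{\xi\eta}|=\delta_{\xi\eta}.
\end{equation}
In particular $|d\log\delta_{\xi\eta}|\le1$, and
\begin{equation}\label{barrier}
\Delta\sqrt{\delta_{\xi\eta}}
=\Big(\frac14\cos^2a_{\xi\eta}-\frac12\Big)\sqrt{\delta_{\xi\eta}}
\le-\frac14\sqrt{\delta_{\xi\eta}} .
\end{equation}

Denote by $|u|_{m,z}$ the $C^{m,1/2}$ norm of a function or tensor $u$
on the hyperbolic unit ball centred at $z$. Let $\BB^m$ be the Banach
space of families $u=(u_\xi)_{\xi\in\partial\HH}$ of functions on
$\HH$ such that $u_{\gamma\xi}\circ\gamma=u_\xi$ for
$\gamma\in\Gamma$ and
$$\|u\|_m=\sup_{z,\xi}|u_\xi|_{m,z}+\sup_{z,\,\xi\ne\eta}
\frac{|u_\eta-u_\xi|_{m,z}}{\sqrt{\delta_{\xi\eta}(z)}}<\infty .$$
We use the same norms for families of tensors. All the norms of the
family $(p_\xi)$ are finite, by (\ref{model}) and the derivative
estimates for the positive harmonic functions $a_{\xi\eta}$ and
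$\pi-a_{\xi\eta}$.

The solvability of the leafwise Laplace equation for H\"older data, up
to a constant, goes back to Ledrappier \cite{Led}. Here is a direct
proof of the version we need.

\begin{lemma}\label{laplace}
There is a bounded linear map ${\mathcal S}:\BB^0\to\BB^2\times
{\mathbb R}$ such that $(v,s)={\mathcal S}f$ satisfies $\Delta
v_\xi=f_\xi+s$ for every $\xi$.
\end{lemma}

\begin{proof}
For $\xi\ne\eta$, solve $\Delta w=f_\eta-f_\xi$ with zero boundary
values on discs exhausting $\HH$. By (\ref{barrier}) and the maximum
principle, these solutions are bounded in absolute value by
$4\|f\|_0\sqrt{\delta_{\xi\eta}}$. Schauder estimates give a limit
solution $w_{\xi\eta}$ on $\HH$ with
\begin{equation}\label{west}
|w_{\xi\eta}|_{2,z}\lesssim\|f\|_0\sqrt{\delta_{\xi\eta}(z)} .
\end{equation}
A bounded harmonic function which tends to zero at all but finitely
many points of $\partial\HH$ is zero. Hence $w_{\xi\eta}$ is unique,
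linear in $f$ and $\Gamma$-equivariant. For the same reason, setting
$w_{\xi\xi}=0$, we have $w_{\xi\eta}+w_{\eta\zeta}=w_{\xi\zeta}$. In
particular $w_{\xi\eta}$ depends continuously on $\xi$.

Let $\nu_z$ be the harmonic measure on $\partial\HH$ seen from $z$,
and put
$$w_\eta(z)=\int w_{\xi\eta}(z)\,d\nu_z(\xi).$$
Then $w_\eta-w_\xi=w_{\xi\eta}$. On the unit ball centred at $z_0$,
the density $d\nu_z/d\nu_{z_0}$ has uniformly bounded derivatives in
$z$. Thus (\ref{west}) gives $w\in\BB^2$ and
$\|w\|_2\lesssim\|f\|_0$.

The function $g=\Delta w_\eta-f_\eta$ does not depend on $\eta$, so it
is a H\"older function on $\Sigma$. Let $s$ be its mean value, and let
$u$ be the solution of $\Delta u=g-s$ on $\Sigma$ with mean zero. We
take $v_\eta=w_\eta-u$.
\end{proof}

We look for the new leaves as the graphs of
$$q_\xi=p_\xi+dv_\xi,\qquad v\in\BB^2 .$$
For a section $q$ of $W'$ write $q^*E_s=e_s(j^1q)A$. Here $e_s$ is a
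real smooth function on the bundle of 1-jets. It is $C^\infty$-small
on bounded sets, also as a function of $s$. By (\ref{pull}), the graph
of $q_\xi$ is a complex curve for $\sigma_0+sA+E_s$ if and only if
\begin{equation}\label{pde}
\Delta v_\xi=e_s(j^1q_\xi)+s .
\end{equation}

Consider the map $(v,s)\mapsto (e_s(j^1q_\xi))_\xi$, from the ball
$\|v\|_2+|s|\le\frac14$ to $\BB^0$. By the mean value formula, its
size and its Lipschitz constant are controlled by the $C^3$ norm of
$e$ on a fixed compact set. Its composition with ${\mathcal S}$ is
therefore a contraction of this ball. The fixed point solves
(\ref{pde}), and it satisfies $\|v\|_2+|s|\le\varepsilon$.

We fix this solution. By Lemma \ref{moser} we may replace $(W,\sigma)$
by $(W',\sigma_0+sA+E_s)$, and we call this last form $\sigma$ again.
It is still $\varepsilon$-close to $\sigma_0$, and now
$\im\sigma=\im\sigma_0$. The graph $L_\xi\subset T^*\HH$ of $q_\xi$ is
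a complex curve. Since (\ref{pde}) is uniformly elliptic along our
solution, Schauder estimates show that the $q_\xi$ are smooth, with
uniformly bounded derivatives of each order.

\section{Regularity of the hypersurface}

So far the curves $L_\xi$ depend on $\xi$ only in a H\"older way, and
two nearby curves could intersect. For $\xi\ne\eta$ consider the
function
$$V=V_{\xi\eta}=a_{\xi\eta}+\tfrac12(v_\eta-v_\xi).$$
It satisfies
\begin{equation}\label{V}
q_\eta-q_\xi=2\,dV,\qquad
|V-a_{\xi\eta}|_{2,z}\le\varepsilon\sqrt{\delta_{\xi\eta}(z)},\qquad
V_{\eta\xi}=\pi-V_{\xi\eta}.
\end{equation}
In particular $V$ is bounded, and it has the same boundary values as
$a_{\xi\eta}$ on $\partial\HH\setminus\{\xi,\eta\}$.

Let us find a linear equation for $V$. A covector $\beta$ may be seen
as a vertical tangent vector to $T^*\HH$. For every section $q$ we
have $q^*(\iota_\beta\sigma_0)=-*\beta+\ii\beta$. Since
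$\im\sigma=\im\sigma_0$, we may write
$$q^*(\iota_\beta\sigma)=-B(j^1q)\beta+\ii\beta ,$$
where the real endomorphism $B(j^1q)$ depends smoothly on the jet, and
is $\varepsilon$-close to $*$ for bounded jets. When $q=q_\xi$, the
left hand side is of type $(1,0)$ on $L_\xi$. Therefore
$*_\xi=B(j^1q_\xi)$ is the Hodge operator of the conformal structure
of $L_\xi$, transported to $\HH$.

Apply Cartan's formula to the homotopy $q^t=q_\xi+2t\,dV$. The form
$\sigma$ is closed and vanishes on $L_\xi$ and $L_\eta$, so we obtain
\begin{equation}\label{lin}
d(B_{\xi\eta}\,dV)=0,\qquad B_{\xi\eta}=\int_0^1B(j^1q^t)\,dt .
\end{equation}
This equation is uniformly elliptic, and its coefficients have
uniformly bounded derivatives. Let $U$ be a primitive of
$-B_{\xi\eta}\,dV$.

\begin{lemma}\label{qc}
The map $G=\exp(U+\ii V)$ is a $(1+\varepsilon)$-quasiconformal
homeomorphism of $\HH$ onto itself. It sends $\eta$ to $0$ and $\xi$
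to $\infty$.
\end{lemma}

\begin{proof}
Since $B_{\xi\eta}$ is $\varepsilon$-close to $*$, the nonconstant
function $F=U+\ii V$ satisfies $|\bar\partial F|\le\varepsilon
|\partial F|$. By Sto\"{\i}low's factorisation \cite[Ch. VI]{LV},
$F=\Phi\circ f$, where $\Phi$ is holomorphic and $f$ is a
$(1+\varepsilon)$-quasiconformal homeomorphism of $\HH$. The map $f$
extends to a homeomorphism of $\HH\cup\partial\HH$, and we may assume
$f(\eta)=0$ and $f(\xi)=\infty$. Then $\im\Phi$ is a bounded harmonic
function with boundary values $\pi$ on the negative axis and $0$ on
the positive axis. Hence $\im\Phi=\arg$, and $G$ is a positive
multiple of $f$.
\end{proof}

In particular $0<V<\pi$. Apply Harnack's inequality and Schauder
estimates \cite{GT} to the positive solutions $V$ and $\pi-V$ of
(\ref{lin}). Together with $q_\eta-q_\xi=2\,dV$, they give, for each
$m$,
\begin{equation}\label{harnack}
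|dV|_{m,z}\lesssim\sin V(z),\qquad
|B_{\xi\eta}-*_\xi|_{m,z}\lesssim\sin V(z).
\end{equation}

Let $f_\xi:(\HH,*_\xi)\to\HH$ be a conformal isomorphism. It is a
smooth $(1+\varepsilon)$-quasiconformal homeomorphism of $\HH$, and we
require $f_\xi(\xi)=\infty$. Put
$$h_\xi=\im f_\xi,\qquad \tau_\xi=d\log h_\xi .$$
The form $\tau_\xi$ does not depend on the remaining choice in
$f_\xi$. Since $h_\xi$ is a positive solution of $d*_\xi dh=0$, the
form $\tau_\xi$ and its derivatives are uniformly bounded. Moreover
\begin{equation}\label{tau}
|\tau_\xi-*p_\xi|\le\varepsilon .
\end{equation}
Indeed, after an isometry it is enough to check this for $\xi=\infty$
at the point $\ii$, with $f_\xi(\ii)=\ii$. By compactness of
normalised quasiconformal maps, $f_\xi$ is then $\varepsilon$-close to
the identity on a fixed ball. So $h_\xi$ is close to $y$, and it is
$C^1$-close because its second derivatives are bounded.

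We shall see that $\tau_\xi$ is the direction in which nearby leaves
depart from $L_\xi$. This rests on a distortion estimate of
Teichm\"uller--Wittich type.

\begin{lemma}\label{dist}
Let $g$ be a quasiconformal homeomorphism of ${\mathbb C}$ fixing
$\pm\ii$, whose Beltrami coefficient satisfies
$|\mu(w)|\le\min(\frac12,c|w|/R)$, with $R\ge3$. Then
$$|g(w)-w|\lesssim\frac{\log R}{R}\qquad{\it for}\quad |w|\le10,$$
with a constant depending only on $c$.
\end{lemma}

\begin{proof}
Let $g_t$, $0\le t\le1$, be the quasiconformal homeomorphism of
${\mathbb C}$ with coefficient $t\mu$ which fixes $\pm\ii$. We measure
the modulus of a round annulus by the logarithm of the ratio of its
radii. For $2<r\le R$, the length-area inequality
\cite[Ch. V, \S 6]{LV} shows that the image by $g_t$ of
$\{2<|w|<r\}$ has modulus at least
$$\int_2^r\frac{ds}{s\,(1+O(s/R))}\ge\log r-O(1).$$
If $|w|\ge r$, this image separates $\pm\ii$ from $g_t(w)$ and
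$\infty$. By Teichm\"uller's modulus theorem \cite[Ch. III]{Ahl}, its
modulus is at most $\log(1+|g_t(w)|)+O(1)$. Consequently
\begin{equation}\label{growth}
\min(|w|,R)\lesssim1+|g_t(w)|\qquad\hbox{for every }w .
\end{equation}

The Ahlfors--Bers variation formula \cite[Ch. V]{Ahl} reads, with
$u=g_t(w)$,
$$\frac{d}{dt}g_t(w)=-\frac1\pi\int_{\mathbb C}\nu_t(\zeta)\,
\frac{u^2+1}{(\zeta^2+1)(\zeta-u)}\,d{\rm Area}(\zeta),\qquad
|\nu_t\circ g_t|=\frac{|\mu|}{1-t^2|\mu|^2}.$$
By (\ref{growth}), $|\nu_t(\zeta)|\lesssim\min(1,(1+|\zeta|)/R)$. For
$|w|\le10$ the point $u$ stays bounded. The kernel is then a sum of
three simple poles with bounded residues, and it is $O(|\zeta|^{-3})$
at infinity. The integral is therefore bounded by a multiple of
$$\frac1R+\int_1^R\frac rR\,\frac{dr}{r^2}+\int_R^\infty\frac{dr}{r^2}
\lesssim\frac{\log R}{R}.$$
Integrating in $t$ gives the result.
\end{proof}

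Suppose that $\delta_{\xi\eta}(z)$ is small. By (\ref{V}), $V$ is
close to $0$ or to $\pi$ on the unit ball centred at $z$. We set
$\theta=V$ in the first case and $\theta=V-\pi$ in the second one.
Thus $\theta$ is small and nonzero, and it changes sign when $\xi$ and
$\eta$ are exchanged.

\begin{lemma}\label{secant}
There is $\delta_0>0$, independent of $\sigma$ near $\sigma_0$, such
that at every point where $0<\delta_{\xi\eta}\le\delta_0$ we have
$$\Big|\frac{q_\eta-q_\xi}{2\theta}-\tau_\xi\Big|\lesssim
|\theta|\log\frac1{|\theta|} .$$
\end{lemma}

\begin{proof}
After an isometry, we may assume that the point is $\ii$ and that
$\xi=\infty$. Normalise $f_\xi(\ii)=\ii$. Compose the map $G$ of Lemma
\ref{qc} with a real affine map, so as to obtain a map $G_1$ fixing
$\ii$ and $\infty$. Let $b=G_1(\eta)$ and $R=|b|$. Then
$V=\arg(G_1-b)$, and so $R=|\cot\theta(\ii)|$ is large. On the unit
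ball $D$ centred at $\ii$, the map $G_1$ is $\varepsilon$-close to the
identity and $\theta=\arg(1-G_1/b)$. Hence
\begin{equation}\label{theta}
\theta/\theta(\ii)=\im G_1+O(1/R)\qquad{\rm on}\ D .
\end{equation}

By (\ref{harnack}) and the definition of $U$, the Beltrami coefficient
of $G_1$ with respect to the conformal structure $*_\xi$ is
$O(\sin V)$ on the whole of $\HH$. Therefore the coefficient of
$g=f_\xi\circ G_1^{-1}$ satisfies $|\mu|\le\frac12$ and
$$|\mu(w)|\lesssim\frac{\im w}{|w-b|}\le\frac{2|w|}{R}.$$
Extend $g$ to ${\mathbb C}$ by reflection and apply Lemma \ref{dist}.
We get $|f_\xi-G_1|\lesssim(\log R)/R$ on $D$. By (\ref{theta}), the
function $u=\theta/\theta(\ii)-h_\xi$ is $O((\log R)/R)$ on $D$.

On the other hand, (\ref{lin}) gives
$$d*_\xi du=\frac1{\theta(\ii)}\,d\big((*_\xi-B_{\xi\eta})\,dV\big).$$
By (\ref{harnack}), the right hand side is $O(1/R)$ in $C^{1/2}(D)$.
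The interior gradient estimate yields $|du(\ii)|\lesssim(\log R)/R$.
Since $du(\ii)=dV(\ii)/\theta(\ii)-\tau_\xi(\ii)$, this is the claim.
\end{proof}

We can now finish the proof of Proposition \ref{stab}. Reduce
$\delta_0$ so that the left hand side in Lemma \ref{secant} is at most
$\frac14$. Then take $\sigma$ so close to $\sigma_0$ that
$\varepsilon$ is much smaller than $\delta_0$.

{\bf (1)} {\it The leaves are disjoint.} At a point where
$\delta_{\xi\eta}\ge\delta_0$, (\ref{model}) and (\ref{V}) give
$|q_\eta-q_\xi|\ge\delta_0$. At the other points, Lemma \ref{secant}
and (\ref{tau}) give
$$0<|\theta|\le|q_\eta-q_\xi|\le3|\theta| .$$
Thus $(z,\xi)\mapsto q_\xi(z)$ is continuous, injective and
$\Gamma$-equivariant. It induces a homeomorphism from $M_0$ onto a
compact subset $M\subset W'$, and it sends the leaves of $M_0$ to
complex curves. This gives (ii).

{\bf (2)} {\it Nearby leaves have nearby tangents.} Suppose that
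$0<r=|q_\eta(z)-q_\xi(z)|<\delta_0$. By (1), $r$ is comparable to
$|\theta(z)|$. Use (\ref{harnack}), and apply Lemma \ref{secant} to
both $(\xi,\eta)$ and $(\eta,\xi)$. We obtain
$$|j^1q_\eta(z)-j^1q_\xi(z)|\lesssim r,\qquad
|\tau_\eta(z)-\tau_\xi(z)|\lesssim r\log\tfrac1r .$$

{\bf (3)} {\it The set $M$ is a hypersurface satisfying (i).} For
$m=q_\xi(z)$, let $P_m$ be the hyperplane spanned by $T_mL_\xi$ and
the vertical vector $\tau_\xi(z)$. Work in a local trivialisation of
$T^*\HH$. Let $m'=q_\eta(z')$ be at a small distance $r$ from $m$, and
put $m''=q_\eta(z)$. Since the $q_\eta$ are uniformly smooth, $m''$ is
at distance $O(r)$ from $m$, and $m'-m''$ lies within $O(r^2)$ of
$T_{m''}L_\eta$. By (2), it also lies within $O(r^2)$ of $T_mL_\xi$.
By Lemma \ref{secant}, $m''-m$ lies within $O(r^2\log\frac1r)$ of
${\mathbb R}\tau_\xi(z)$. Using (2) again, and the bounds on the
derivatives of $\tau_\eta$, we find
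$${\rm dist}(m'-m,P_m)\lesssim r^2\log\tfrac1r,\qquad
{\rm angle}(P_m,P_{m'})\lesssim r\log\tfrac1r .$$
All the secants of $M$ near $m$ are thus almost parallel to $P_m$, and
the projection of $M$ to $P_m$ is injective near $m$. By invariance of
domain, $M$ is locally a graph over an open subset of $P_m$. The first
estimate says that this graph is differentiable, with tangent
hyperplanes $P$. The second one gives (i).

Furthermore, the curve $\xi\mapsto q_\xi(z)$ is close to the unit
circle $\xi\mapsto p_\xi(z)$, and it is transverse to the rays by
(\ref{tau}). Hence it bounds a star-shaped domain, and $M$ bounds a
disc bundle.

{\bf (4)} {\it The normal bundle is positive.} The form $\sigma$
identifies $N_\FF$ with the cotangent bundle of the leaves,
holomorphically along each leaf. The Poincar\'e metric of $L_\xi$ is
$\tau_\xi^2+(*_\xi\tau_\xi)^2$. It is continuous on $M$ by (2). Its
leafwise derivatives of every order are bounded, hence they are
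continuous too. The dual metric has positive curvature, which gives
(iii). This proves Proposition \ref{stab}.

\section{The two sides of the hypersurface}

For sets invariant by a holomorphic foliation, the next result is due
to Brunella \cite{Br1} \cite[Proposition 3.1]{Br2}. We adapt his
method, using only the leaves contained in $M$.

\begin{proposition}\label{convex}
Let $X$ be a compact complex surface, and let $M\subset X$ be a
two-sided compact Levi-flat hypersurface of class $C^1$ with positive
normal bundle. Then $X\setminus M$ is strongly pseudoconvex: it has a
smooth exhaustion which is strictly plurisubharmonic outside a compact
set.
\end{proposition}

\begin{proof}
Fix a hermitian form $\omega$ on $X$. Cover $M$ by finitely many small
open sets $U_j$, each relatively compact in a chart $(z,w)$ where the
plaques are graphs $w=\varphi_t(z)$. We let $t$ vary in a compact
interval whose interior accounts for all the plaques meeting
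$\overline{U_j}$. Let $n_j(z,t)$ be the norm in $N_\FF$ of
$\partial/\partial w$ at $(z,\varphi_t(z))$. By positivity, the
functions $-\log n_j(\cdot,t)$ are uniformly strictly subharmonic. On
$U_j\setminus M$ define
$$u_j(z,w)=\sup_t\big\{-\log|w-\varphi_t(z)|-\log n_j(z,t)
+|w-\varphi_t(z)|^2\big\}.$$
The Levi form of each function in braces is at least $c\,\omega$, for
a fixed $c>0$. The function $u_j$ is continuous, so
$\ii\partial\bar\partial u_j\ge c\,\omega$ as currents.

Let $\rho$ be a $C^1$ defining function of $M$. When we approach $M$,
$$\inf_t|w-\varphi_t(z)|=\frac{|\rho|}{2|\partial\rho/\partial w|}
\,(1+o(1)).$$
On $M$ we have $|\partial\rho/\partial w|=n_j\|\partial\rho\|$, where
the last norm is taken in $N_\FF^*$. Extend $\|\partial\rho\|$
continuously to a neighbourhood of $M$. Then
$$u_j=-\log|\rho|+\log(2\|\partial\rho\|)+o(1).$$
Thus $u_j\to+\infty$ and $u_j-u_k\to0$, uniformly, near $M$.

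Choose smooth functions $\chi_j:U_j\to[0,1]$ with compact support,
such that the sets $\{\chi_j=1\}$ cover a neighbourhood of $M$. Fix
$\kappa>0$ with $\kappa\,\ii\partial\bar\partial\chi_j\ge-\frac
c2\omega$ for all $j$, and set
$$u(p)=\max_{j:\,p\in U_j}\big(u_j(p)+\kappa\chi_j(p)\big).$$
Close to $M$ we have $|u_j-u_k|<\kappa$, so the index $j$ does not
contribute to the maximum near $\partial U_j$. Therefore, close to
$M$, the function $u$ is continuous and $\ii\partial\bar\partial
u\ge\frac c2\omega$. Richberg's theorem \cite{Ric} gives a smooth
strictly plurisubharmonic function at bounded distance from $u$. A
cut-off away from $M$ turns it into the required exhaustion.
\end{proof}

\section{Conclusion of the proof}

Let us say that a complex surface $X$ {\it has a tube} if there are a
closed hyperbolic surface $\Sigma$, a smooth embedding $\jmath:W\to X$
and a holomorphic symplectic form $\Omega$ on $X$ such that
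$\jmath^*\Omega\in{\mathcal U}_\Sigma$. This condition is stable under
small deformations of $(X,\Omega)$. By Proposition \ref{stab}, such a
surface contains a Levi-flat hypersurface satisfying (i), (ii), (iii).

\begin{proof}[Proof of Theorem \ref{tube}]
We show that $X_t$ has a tube for small $t\ne0$. Give $\Sigma$ its
hyperbolic metric. The contraction $n\mapsto(\iota_n\Omega_0)|_\Sigma$
identifies the normal bundle of $\Sigma$ with the canonical bundle,
hence with $T^*\Sigma$. Let $\psi:T^*\Sigma\to X_0$ be a smooth
tubular neighbourhood inducing this identification.

The form $\psi^*\Omega_0$ is closed, and its pull-back to the zero
section vanishes. Its contraction with the radial vector field has
linear part $\lambda$. So Cartan's formula gives
$m_t^*\psi^*\Omega_0=t\,d\lambda+O(t^2)$. It follows that
$$\frac1t\,m_t^*\psi^*\Omega_t\longrightarrow d\lambda+a,\qquad
a=\Big(\frac{d\Omega_t}{dt}\Big|_{t=0}\Big)\Big|_\Sigma ,$$
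in $C^\infty$ on compact subsets of $T^*\Sigma$.

By hypothesis $\int_\Sigma a\ne0$. Since $H^{1,1}(\Sigma)={\mathbb
C}$, we can write $a=-\ii\kappa A+d\beta$, with $\kappa\ne0$ and
$\beta$ a smooth $(1,0)$-form. The fibrewise affine map
$T(p)=\kappa p-\beta$ of the canonical bundle satisfies
$T^*\lambda=\kappa\lambda-\beta$, and so
$T^*(d\lambda+a)=\kappa\sigma_0$. For the embeddings
$\jmath_t=\psi\circ m_t\circ T$ of $W$ we obtain
$$\jmath_t^*\Big(\frac{\Omega_t}{\kappa t}\Big)\longrightarrow
\sigma_0 .$$
These forms belong to ${\mathcal U}_\Sigma$ for small $t\ne0$, and
$\jmath_t(W)$ shrinks to $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first obtain (i), (ii), (iii) for tori. Let $X_0$ be the Jacobian
of a curve $\Sigma$ of genus two, with $\Sigma\subset X_0$. Let
$\Omega$ be a nonzero holomorphic 2-form and $\omega$ a constant
K\"ahler form. The constant forms
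$$\Omega_t=\Omega+t\omega-t^2\,\frac{\omega\wedge\omega}
{2\,\Omega\wedge\bar\Omega}\,\bar\Omega$$
satisfy $\Omega_t\wedge\Omega_t=0$, and $\int_\Sigma\Omega_t=
t\int_\Sigma\omega$. By the previous proof, they define tori which
have a tube, for small $t\ne0$. Hence there is a nonempty open set of
real bases of ${\mathbb C}^2$ which generate lattices $\Lambda'$ such
that ${\mathbb C}^2/\Lambda'$ has a tube.

Now let $X={\mathbb C}^2/\Lambda$ be any torus. Since
$\Lambda\otimes{\mathbb Q}$ is dense in ${\mathbb C}^2$, we can choose
such a lattice $\Lambda'$ inside $\Lambda\otimes{\mathbb Q}$.
Multiplication by a suitable integer gives a finite unramified
covering $X\to{\mathbb C}^2/\Lambda'$. A connected component of the
preimage of our disc bundle is the corresponding disc bundle over a
finite covering of $\Sigma$. Its boundary $M$ satisfies (i), (ii) and
(iii).

For K3 surfaces we use the standard theory of periods \cite{Huy}. Let
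$\Lambda$ now denote the K3 lattice, and let ${\mathcal D}$ be the
space of oriented positive planes in $\Lambda\otimes{\mathbb R}$. Let
${\mathcal O}\subset{\mathcal D}$ be the set of periods of marked K3
surfaces which have a tube. It is invariant by $O(\Lambda)$, and it is
open by the local Torelli theorem. Two K3 surfaces with the same
period are isomorphic, so every K3 surface with period in ${\mathcal
O}$ has a tube.

If $X$ has Picard number less than 20, its period $P$ is not a
rational plane. Verbitsky deduced the following from Ratner's theorem
\cite[Theorem 2.5]{Ver}. If $P$ contains no nonzero rational vector,
its orbit is dense in ${\mathcal D}$. If $P$ contains exactly one
rational line, the closure of its orbit contains all the planes of
${\mathcal D}$ through that line. It is therefore enough to show that,
for every $k\in\Lambda$ with $k^2>0$, some plane of ${\mathcal O}$
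contains $k$.

Choose a primitive $c\in\Lambda$ orthogonal to $k$, with $c^2>0$. The
space $\{k,c\}^\perp$ has signature $(1,19)$. Choose in it a very
general real vector $u$ with $u^2=k^2$. By surjectivity of the period
map there is a K3 surface $X_0$ with period $k+\ii u$, and its Picard
group is ${\mathbb Z}c$. One of $\pm c$ is ample. It has no base
points, because the Picard number is one \cite[Ch. 2]{Huy}. So it is
the class of a smooth connected curve $\Sigma$ of genus
$\frac12c^2+1\ge2$. The local Torelli theorem provides a smooth family
$(X_t,\Omega_t)$ with
$$[\Omega_t]=k+\ii\Big(\sqrt{1-t^2c^2/k^2}\;u+tc\Big).$$
Here $\int_\Sigma\Omega_t=\pm\ii\,t\,c^2$. Thus $X_t$ has a tube for
small $t\ne0$, and its period plane contains $k$.

It remains to prove (iv), in both cases. The hypersurface $M$ is
connected and bounds a disc bundle, so $X\setminus M$ has two
components. They are strongly pseudoconvex by Proposition
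\ref{convex}. By Grauert's theorems \cite{Pet}, they are Stein unless
they contain compact curves, and any irreducible such curve has
negative self-intersection. As $K_X$ is trivial, the adjunction
formula shows that such a curve is smooth and rational.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The surface $X$ has no curves, so both components of $X\setminus M$
are Stein. Suppose that a holomorphic foliation near $M$ leaves $M$
invariant. On each component choose two generically independent
holomorphic 1-forms. The slope of the foliation with respect to them
is meromorphic on a collar of $M$, and it extends to the whole
component by the Hartogs--Levi theorem. We obtain a singular
holomorphic foliation on $X$, given by a nonzero section of
$\Omega_X^1\otimes L$ for a line bundle $L$ with $c_1(L)=0$.

On a K3 surface, $L$ is trivial and there is no such section. On a
torus, $\Omega^1_X$ is trivial, so $L$ has a nonzero section and is
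trivial too. The foliation is then linear, and its leaves are covered
by ${\mathbb C}$. But the leaves of $M$ are covered by $\HH$, a
contradiction. The last assertion follows because the Levi foliation
of a real analytic hypersurface extends to a neighbourhood.
\end{proof}

\section{Further remarks}

Let us make the link with the flat bundle of the Introduction
explicit. The map
$$(z,w)\longmapsto\Big(\frac{\ii}{y}+\frac{2}{z-w}\Big)dz$$
identifies the complement of the diagonal in
$\Gamma\backslash(\HH\times{\mathbb C}P^1)$ with $T^*\Sigma$. It
transforms $\sigma_0$ into $2\,dw\wedge dz/(z-w)^2$, and $M_0$ into
$\{w\in\partial\HH\}$. Under a general perturbation the foliation
$dw=0$ is destroyed, and Proposition \ref{stab} says that its minimal
set persists. The modulus of continuity in (i) is the one found by
Hurder and Katok \cite{HK} for the transverse derivative of the weak
foliations of volume preserving Anosov flows in dimension three. We
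have not proved that it is optimal here, and Theorem \ref{main} says
nothing about hypersurfaces of class $C^2$.

Theorem \ref{tube} does not require compactness, so it also applies
away from the poles of a meromorphic 2-form.

\begin{example}
{\rm Take a smooth cubic $D$ and a smooth quartic in ${\mathbb C}P^2$,
meeting transversely, and blow up the twelve intersection points. The
2-form with a simple pole on $D$ becomes symplectic outside the strict
transform of $D$. This open set contains the strict transform $\Sigma$
of the quartic. Now move one of the twelve points along $D$, with
nonzero speed. Up to a nonzero constant, $\int_\Sigma\Omega_t$ is the
integral of the residue form along the path of that point, so Theorem
\ref{tube} applies. Blowing down, we get a compact subset of ${\mathbb
C}P^2$ which is a Levi-flat hypersurface of class $C^{1,\alpha}$
outside at most twelve points.}
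\end{example}

Such singular points cannot be removed by our method. A tube around a
smooth plane curve of degree $d$ and genus $g$ is a circle bundle with
Euler number $d^2$, whereas $2g-2=d^2-3d$. By the Milnor--Wood
inequality it carries no foliation transverse to the fibres. On a
symplectic surface the adjunction formula gives $\Sigma^2=2g-2$, which
is exactly the extremal case of that inequality.

Finally, the period of a K3 surface of Picard number 20 has a closed
orbit, so the argument of Section 5 does not apply to it. We see no
geometric obstruction for these surfaces. To include them, one could
try to estimate the size of ${\mathcal U}_\Sigma$ as the genus of
$\Sigma$ grows.

\end{document}
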